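\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\db}{\bar{d}}

\begin{document}

\title[Optimal transport and permutation factorizations]{Optimal transport and the combinatorics of permutation factorizations in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}


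\begin{abstract}
A transitive factorization of a permutation is a map on a surface, and so it carries a distance. We study the least cost of moving prescribed amounts of mass between $k$ random vertices of a random map. The main result is an exact formula for the mean of this cost, for all $k$, all masses, all face degrees and every genus. It involves only the distances to a single vertex. The formula follows from a symmetry: when the map is cut open along an optimal transport tree, the law of the result does not depend on the masses. Particular cases include the $m$-hypermaps of Bousquet-M\'elou and Schaeffer, the branched covers counted by Hurwitz numbers, and maps on nonorientable surfaces. We apply the formula to solve the random assignment problem on the Brownian sphere. The mean length of an optimal matching between two samples of $N$ points is a terminating hypergeometric series, asymptotic to $\frac{4\Gamma(1/4)}{3\pi}N^{3/4}$ times the mean distance between two points.
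\end{abstract}

\maketitle

\section{Introduction and the transport cost}\label{s1}

We write $[k]=\{1,\ldots,k\}$ and $(a)_j=a(a+1)\cdots(a+j-1)$. A \emph{demand vector} on a finite set $I$ is a real vector $c=(c_i)_{i\in I}$ with sum $0$. For $S\subseteq I$ we let $c_S=\sum_{i\in S}c_i$. The hyperplanes $c_S=0$, for $\emptyset\ne S\subsetneq I$, are called \emph{walls}. A demand vector on no wall is \emph{generic}, and the connected components of the set of generic vectors are called \emph{chambers}. These walls are familiar from the theory of double Hurwitz numbers~\cite{gjv}.

Consider a finite graph whose edges are either all one-way or all two-way. An \emph{arc} is an edge with a direction in which it may be traversed. We let $d(x,y)$ be the least number of arcs in a path from $x$ to $y$; this will always be finite. For a demand vector $c$ on the vertices, a \emph{flow} assigns a nonnegative number to each arc so that inflow minus outflow at each vertex $v$ equals $c_v$. A \emph{potential} is a real function $s$ on the vertices that increases by at most $1$ along each arc. We call $s(v)$ the \emph{height} of $v$, and say that an arc, or its edge, is \emph{tight} if the increase is exactly $1$.

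This paper is about the \emph{transport cost}
\begin{equation}\label{dual}
W(c)=\min_{f\text{ a flow}}\ \sum_{a}f(a)=\max_{s\text{ a potential}}\ \sum_v c_v\,s(v).
\end{equation}
The second equality is linear programming duality, which also says that a flow and a potential are both optimal if and only if the flow uses only tight arcs. If $c$ equals $-1$ at $x_1,\ldots,x_N$, equals $1$ at $y_1,\ldots,y_N$, and vanishes elsewhere, then we obtain the \emph{assignment cost}
\begin{equation}\label{assign}
W_N=\min_{\tau\in\cS_N}\ \sum_{i=1}^N d(x_i,y_{\tau(i)}).
\end{equation}
When the $N^2$ distances are replaced by independent exponential variables of mean $1$, the mean of $W_N$ is $\sum_{i\le N}i^{-2}$. This is Parisi's formula, proved in~\cite{lw,nps}. Exact results are also available on lines and trees, where the flow is forced. For random points in a cube of dimension $p\ge3$, the mean is asymptotic to a constant times $N^{1-1/p}$ (see~\cite{bb}), but no formula for the constant is known.

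Our graphs come from permutation factorizations. Carrell and Goulden~\cite{cg} gave a differential equation for the content series, a solution of the KP hierarchy that counts such factorizations, and deduced the formulas for Hurwitz numbers and $m$-hypermap numbers in genus $0$. The enumeration has since been carried out in every genus~\cite{aceh,bdks}. Less is known about the geometry of the objects being counted. Bijections with trees, such as that of Bousquet-M\'elou and Schaeffer~\cite{bms}, give access to the distances from one vertex~\cite{bdg,cs}. Miermont's bijection with several sources~\cite{m1} gives the three mutual distances among three vertices of a planar quadrangulation~\cite{bg}. We know of no such formula for four or more vertices, whereas~(\ref{assign}) depends on $N^2$ distances among $2N$ vertices.

There is, however, a sign of further structure. From a recurrence that follows from the KP hierarchy~\cite{gj}, Chapuy~\cite{ch} deduced that the second moment of a Voronoi cell of a Brownian surface is independent of the genus. He asked for a symmetry of these surfaces that explains this, and suggested that it might have other uses. We give a symmetry of this kind for finite maps, and use it to determine the mean of $W(c)$. To our knowledge, no exact formula was previously known for the transport problem on a random surface.

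In Section~\ref{s2} we describe the families of maps and state the main result. Section~\ref{s3} extends the Cycle Lemma to plane trees that carry a flow, and Section~\ref{s4} selects a canonical optimal tree in a map. In Section~\ref{s5} we combine these to obtain the symmetry, which expresses the whole law of the optimal tree in terms of a single tree of geodesics. The main result is deduced in Section~\ref{s6}.

Three applications are given in Section~\ref{s7}. The first is to transposition factorizations. The second evaluates the mean of~(\ref{assign}) on the Brownian sphere, a space of Hausdorff dimension $4$, for every $N$. The third shows that a Voronoi cell of a Brownian surface, with arbitrary delays, has the same volume in law as a ball.

\section{Permutation factorizations, maps and the mean transport cost}\label{s2}

Fix a finite set of polygons, and number all their corners. A \emph{gluing} identifies the sides in pairs so as to form a connected closed surface. The vertices and edges of the resulting map are the classes of corners and of sides. We consider the following families of gluings.

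\begin{enumerate}
\item \emph{Maps.} Fix a closed surface, orientable or not, and take all gluings that produce it. Edges are two-way. For \emph{bipartite maps}, the corners of each polygon are also colored alternately by $\bZ_2$, and gluings must respect the colors.
\item \emph{Hypermaps.} Each polygon is black or white, and its boundary is a directed cycle. Black sides are glued to white sides, respecting direction, so the surface is orientable. Take all such gluings of a fixed genus $g$. Edges are one-way.
\item \emph{$m$-Hypermaps.} Let $m\ge2$ and let $\al$ be a partition of $n$ with $l(\al)$ parts. In (2), take $n$ black $m$-gons, and a white $m\al_i$-gon for each part $\al_i$. The corners are colored by $\bZ_m$, with the color increasing by $1$ along each side, and gluings must respect the colors.
\end{enumerate}

In (3), let $\pi_i$ be the permutation of the black polygons given by rotation about the vertices of color $i$. Then, with the usual convention for the order of a product, $(\pi_1,\ldots,\pi_m)$ is a transitive factorization of genus $g$ of a permutation in the conjugacy class $\cC_\al$ (see~\cite{bms,lz}). Each such factorization arises from $n!/|\cC_\al|$ gluings. These are the factorizations counted by the content series with weight $(1+x)^m$ in~\cite{cg}.

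Throughout, $\cF$ is any one of these families, and is assumed to be nonempty. A uniform element of $\cF$ has the law of a uniform rooted map of the corresponding type. All distances are finite, since in (2) and (3) every edge lies on a directed cycle. By Euler's formula, all elements of $\cF$ have the same number $V$ of vertices. A \emph{labelled gluing} is an element of $\cF$ with a bijection from its vertices to $[V]$, and $\bP$ and $\bE$ refer to a uniformly random labelled gluing. Thus $1,\ldots,k$ are $k$ distinct random vertices. A demand vector on $[k]$ is extended by zero to $[V]$.

Let $\db=\bE\,d(1,2)$. For $2\le k\le V$ and $1\le j\le k-2$, let $D_j^{(k)}$ be the mean of the $j$th smallest of
\[ d(2,1),\ d(3,1),\ \ldots,\ d(k-1,1), \]
and let $D^{(k)}_0=0$ and $D^{(k)}_{k-1}=2\db$. The following is our main result.

\begin{theorem}\label{main}
For every family $\cF$, every $k$ with $2\le k\le V$, and every demand vector $c$ on $[k]$,
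\begin{equation}\label{formula}
\bE\,W(c)=\frac14\sum_{j=1}^{k-1}\frac{D^{(k)}_j-D^{(k)}_{j-1}}{\binom{k-2}{j-1}}\sum_{\substack{S\subset[k]\\|S|=j}}|c_S| .
\end{equation}
Moreover, $D^{(k)}_j+D^{(k)}_{k-1-j}=2\db$ for $0\le j\le k-1$.
\end{theorem}

On a tree with two-way edges, $W(c)$ is the sum of $|c_S|$ over the cuts defined by the edges. Theorem~\ref{main} says that, on average, a map of any genus also has a cost that is a sum over cuts.

For example, when $c=(1,1,-1,-1)$ the theorem gives $\bE\,W_2=\frac32D^{(4)}_1+\frac12D^{(4)}_2$. There are nine rooted planar quadrangulations with two faces. As metric spaces, one is a $4$-cycle, four are stars and four are paths. For these three spaces, the left side equals $2$, $3$, $\frac83$ and the right side equals $\frac73$, $\frac{11}4$, $\frac{17}6$. So the identity fails for each map, but both sides have average $\frac{74}{27}$.

As a second example, the $m$-hypermap with $n=1$ is a directed cycle. With $k=m$, formula~(\ref{formula}) then reduces to Kac's identity~\cite{kac} for the mean of the largest partial sum of a randomly permuted sequence with sum $0$.

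\section{A cycle lemma for plane trees}\label{s3}

Consider a plane tree with $e$ oriented edges and a root corner. Walk once around the tree from the root, and write $+1$ for each side traversed in the direction of its edge and $-1$ for each other side. This gives the \emph{contour word} $w=w_1\cdots w_{2e}$. It is \emph{balanced}, meaning that its letters sum to $0$. We call the tree a \emph{closure} of $w$. Equivalently, a closure is a noncrossing matching of the letters $+1$ with the letters $-1$. Positions in $w$ are read modulo $2e$.

Let $c$ be a generic demand vector on a set $I$ of size $e+1$. A tree on the vertex set $I$ has exactly one orientation that carries a flow with demands $c$. In this orientation each edge points into the side $A$ for which $c_A>0$, and carries the amount $c_A$. A \emph{$c$-closure} of $w$ is a closure of $w$ whose vertices are labelled by $I$ in such a way that it has this orientation.

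\begin{lemma}\label{cycle}
If $c$ is generic, then every balanced word of length $2e$ has exactly $e!$ $c$-closures.
\end{lemma}

\begin{proof}
We use induction on $e$, the case $e=0$ being trivial.

Suppose first that $c$ has only one negative entry. Then all edges point away from the vertex with that entry, and the corners of this vertex are the places where the partial sums of $w$ are least. Read cyclically from such a place, $w$ is a Dyck word, and the matching must be the usual matching of parentheses. The other $e$ labels are arbitrary, so there are $e!$ $c$-closures.

It remains to show that the number does not change when $c$ crosses the wall $c_S=0$ at a point $c^0$ that lies on no other wall. Only trees with an edge separating $S$ from $I\setminus S$ change their orientation. Let $L=2|S|-1$. If the contour enters $S$ at position $i$, then it leaves $S$ at position $i+L$, and the two subwords between these positions are balanced. The rest of the tree consists of a $c^0|_S$-closure of one subword and a $c^0|_{I\setminus S}$-closure of the other. Both restrictions of $c^0$ are generic. By induction there are $(|S|-1)!\,(e-|S|)!$ choices, whatever the two subwords are.

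Thus we need only count the possible positions $i$. Let $\si_i=w_i+\cdots+w_{i+L-1}$. When $c_S>0$, the conditions are $w_i=1$, $w_{i+L}=-1$ and $w_{i+1}+\cdots+w_{i+L-1}=0$. Together they are equivalent to $(\si_i,\si_{i+1})=(1,-1)$. When $c_S<0$, the condition is $(\si_i,\si_{i+1})=(-1,1)$. Now $(\si_i)$ is a cyclic sequence of odd integers with increments in $\{0,\pm2\}$, so it passes from $1$ to $-1$ as often as from $-1$ to $1$.
\end{proof}

For alternating words, Lemma~\ref{cycle} is essentially Kochetkov's count of weighted plane trees~\cite{koc}. Oriented trees in these chambers also appear in the work of Gendron and Tahar~\cite{gt}, and a wall-crossing argument for counting plane trees was used by Yakovlev~\cite{yak}. What we need is that the count is the same for each individual word.

\section{Constructing the optimal tree}\label{s4}

Optimal flows are usually far from unique, so we need a rule for choosing one. The rule must be one that can still be checked after the map has been cut open.

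Let $T$ be a tree in the graph of a gluing, with vertex set $S$. A thin neighborhood of $T$ is a disc, and its boundary passes once through every corner at a vertex of $S$. The \emph{tour} of $T$ is the walk along this boundary. It starts at the lowest numbered of these corners, in a direction fixed in advance for each corner. When the tour \emph{meets} an end of an edge, it follows that edge if the edge is in $T$, and steps across it otherwise. We use two facts.
\begin{itemize}
\item The tours of two trees on $S$ agree until they meet an edge that lies in exactly one of the trees.
\item If $a\in T$, and $X$ is the component of $T-a$ that does not contain the starting corner, then the tour visits $X$ exactly between its two passages along $a$. We call $X$ the \emph{far side} of $a$.
\end{itemize}

Now fix a potential. Each tight edge has a \emph{bottom} and a \emph{top}, and is oriented upwards. Let $G$ be the set of tight edges with both ends in $S$, and let $c$ be a generic demand vector on $S$. A tree $T\subseteq G$ with vertex set $S$ is \emph{feasible} if it carries a flow with demands $c$. By genericity, this flow is positive on every edge of $T$. The tree is \emph{canonical} if, in addition, its tour meets every edge of $G\setminus T$ at the bottom before meeting it at the top.

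Trees defined by this condition on the tour were introduced by K\'alm\'an and T\'othm\'er\'esz under the name of Jaeger trees, building on work of Bernardi~\cite{ber}. The next lemma is a form of their dissection theorem for root polytopes~\cite{kt}. We give a direct proof, which makes no use of orientability.

\begin{lemma}\label{canon}
If $G$ carries a flow with demands $c$, then there is exactly one canonical tree.
\end{lemma}

\begin{proof}
The flows on $G$ form a nonempty polytope. The support of an extreme point is a forest, and by genericity this forest is connected and spans $S$. So feasible trees exist.

For a feasible tree, list the edges of $G$ in the order in which the tour first meets them. Write $0$ for a tree edge first met at its top, or a nontree edge first met at its bottom, and write $1$ otherwise. Choose a feasible tree $T$ for which this binary word is lexicographically least. Suppose that some $b\in G\setminus T$ is first met at its top. Push flow up $b$, and back along the path in $T$ from the top of $b$ to its bottom. This path descends at least once, so the flow eventually vanishes on an edge $a$ that the path descends. Then $T'=T+b-a$ is feasible. The tops of $a$ and $b$ lie in one component of $T-a$, and their bottoms lie in the other.

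If the tops are on the far side of $a$, then the tour of $T$ meets $a$ at its bottom before it meets $b$. If the bottoms are on the far side, then the tour meets $b$ at its top before it meets $a$. In both cases, the first letter that changes when we pass from $T$ to $T'$ changes from $1$ to $0$. This contradicts the choice of $T$, so $T$ is canonical.

Now let $T$ and $T'$ be distinct canonical trees, and let $a$ be the first edge met that lies in exactly one of them, say $a\in T\setminus T'$. Since $T'$ is canonical, $a$ is first met at its bottom. Hence $a$ points into its far side $X$ in $T$, and $c_X>0$. So some edge $b$ of $T'$ has its top in $X$ and its bottom outside $X$. Then $b\notin T$, and the tour of $T$ meets the bottom of $b$ before its top, and hence before $a$. This contradicts the choice of $a$.
\end{proof}

\section{Opening a map along the optimal tree}\label{s5}

Consider a gluing with a potential, and a tree $T$ of tight edges. The tour of $T$ defines a contour word $w$, whose letters correspond to the polygon sides that make up the edges of $T$. Given any closure $T'$ of $w$, we may unglue these sides and pair them according to $T'$, bottom to bottom and top to top. We call this \emph{regluing}. It has the following properties.

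\begin{enumerate}
\item[(R1)] The polygons and the surface are unchanged, since a disc containing $T$ is replaced by a disc containing $T'$.
\item[(R2)] The tour of $T'$ visits the same corners as the tour of $T$, in the same order. Indeed, this sequence depends only on how the sides outside the tree are glued.
\item[(R3)] Only corners of equal height are identified. So the heights of the corners define a potential on the new gluing, for which $T'$ is tight.
\item[(R4)] The new gluing belongs to $\cF$. In a hypermap, the letters $+1$ come from polygons of one color and the letters $-1$ from polygons of the other. When corners are colored, the color of a corner on the tour is determined by its height.
\end{enumerate}

Cutting a map along paths and sewing it differently is a known technique~\cite{bet,louf}. Here we use all the ways of sewing a tree at once.

We shall need to cut along more than one tree. Let $\cB$ be a partition of $[V]$ into blocks. A demand vector $c$ on $[V]$ is \emph{$\cB$-generic} if $c_A=0$ holds exactly when $A$ is a union of blocks. A \emph{$c$-state} is a labelled gluing together with an optimal potential for $c$ such that no tight edge joins two different blocks.

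In a $c$-state, an optimal flow uses only tight edges inside the blocks. So Lemma~\ref{canon} gives a canonical tree on each block. The \emph{opening} of the state is obtained by ungluing the sides of these trees and forgetting the vertex labels. We retain the gluing of all other sides, the height of each corner, and the block to which each corner belongs.

\begin{theorem}\label{open}
The set of openings of $c$-states is the same for all $\cB$-generic $c$. The $c$-states with a given opening are obtained by choosing a $c|_S$-closure of the contour word of each block $S$. In particular, there are $\prod_{S\in\cB}(|S|-1)!$ of them.
\end{theorem}

\begin{proof}
Let $c$ and $c'$ be $\cB$-generic, and let $O$ be the opening of a $c'$-state. By (R2), $O$ determines the tour and the contour word of each block. Any $c$-state with opening $O$ therefore gives a $c|_S$-closure of each of these words, and is determined by these closures.

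Conversely, choose any such closures, and reglue and label accordingly. By (R1), (R3) and (R4), we obtain a labelled gluing in $\cF$ with a potential. The new trees are tight and carry a flow with demands $c$, so the potential is optimal for $c$. The ends of every other edge keep their heights and their blocks, so no tight edge joins two blocks. By (R2), these ends are also met in the same order as before, so the new trees are canonical. We thus have a $c$-state with opening $O$. The count follows from Lemma~\ref{cycle}.
\end{proof}

When $\cB$ has one block, $c$ is generic. The support of an optimal flow is then connected and spanning, so the optimal potential is unique up to a constant. We normalize it to vanish at the first corner. Each labelled gluing then gives exactly one normalized $c$-state, and we refer to its canonical tree as \emph{the optimal tree} for $c$. If $c_1$ is the only negative entry of $c$, the potential is $d(1,\cdot)$ up to a constant, and the optimal tree is a tree of geodesics from vertex $1$. This gives the following description of the law of the solution to the transport problem.

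\begin{corollary}\label{law}
Let $c$ be a generic demand vector on $[V]$.
\begin{enumerate}
\item As a function on the corners, and up to an additive constant, the optimal potential for $c$ has the same law as the distance from a random vertex.
\item The optimal tree for $c$ has the law of a uniformly chosen $c$-closure of the contour word of the canonical tree of geodesics from a random vertex.
\end{enumerate}
\end{corollary}

Since the labelled tree determines $W(c)$, part (2) determines the whole law of $W(c)$. Note also that openings are counted by the number of gluings times $V!/(V-1)!=V$. For a single source, this is the factor that appears when trees are conjugated as in~\cite{bms}. Theorem~\ref{open} provides a correspondence of this type for every chamber.

Next we compare two particular chambers more closely. This allows us to replace differences of distances by distances to a single vertex.

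\begin{theorem}\label{exchange}
Let $1\le r\le V-2$ and $X=\{2,\ldots,r+1\}$. Then the random vectors
\[ \Big(\max_{x\in X}\big(d(1,x)-d(v,x)\big)\Big)_{r+1<v\le V}\qquad\text{and}\qquad\Big(\max_{x\in X}d(x,1)-d(v,1)\Big)_{r+1<v\le V} \]
have the same law.
\end{theorem}

\begin{proof}
Let $c_x=V$ for $x\in X$ and $c_v=-1$ for $v>r+1$. Let $c'_i=-1$ for all $i\ne1$. Choose $c_1$ and $c'_1$ to make the sums zero. Both vectors are generic. In a tree on $[V]$, call the smallest subtree containing $\{1\}\cup X$ the \emph{core}. For both $c$ and $c'$, the edges outside the core point towards the core. The edges of the core point away from $1$ for $c$, and towards $1$ for $c'$.

Let $s$ be the optimal potential, and let $h$ be its minimum on the core of the optimal tree. For $c$, we have $h=s(1)$ and $s(x)=h+d(1,x)$ for $x\in X$. Moreover, every vertex $v$ has a tight directed path to some $x\in X$, so $s(v)=\max_{x\in X}(s(x)-d(v,x))$. For $c'$, we have $s(v)=s(1)-d(v,1)$ for all $v$, and $h=\min_{x\in X}s(x)$. So the two vectors in the statement are $(s(v)-h)_{v>r+1}$, for $c$ and for $c'$ respectively. By Theorem~\ref{open}, it suffices to find a bijection from the $c$-closures to the $c'$-closures of each balanced word that preserves this vector.

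Given a $c$-closure, keep the matching and the labels outside the core, and let $w'$ be the cyclic word formed by the letters of the core. As in the proof of Lemma~\ref{cycle}, $w'$ has a unique closure directed away from some root vertex, and a unique closure directed towards some root vertex. Replace the first by the second. In both closures, the vertices other than the root and the leaves correspond to the cyclic factors $(+1,+1)$ of $w'$, and have the height of the corner between the two letters. The leaves other than the root correspond to the factors $(+1,-1)$ in the first closure, and to the factors $(-1,+1)$ in the second.

Give the new root the label $1$. Keep the label of each factor $(+1,+1)$, and move the label of each factor $(+1,-1)$ to the next factor $(-1,+1)$. All leaves of the core other than the root have labels in $X$, so the result is a $c'$-closure whose core has the word $w'$. The construction is reversible. It preserves $h$, and the height of each label $v>r+1$.
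\end{proof}

\section{Crossing walls and the proof of the main result}\label{s6}

\begin{proposition}\label{cuts}
There are numbers $\la_j=\la_{V-j}$, depending only on $\cF$, such that every demand vector $c$ on $[V]$ satisfies
\[ \bE\,W(c)=\frac14\sum_{\emptyset\ne S\subsetneq[V]}\la_{|S|}\,|c_S| . \]
\end{proposition}

\begin{proof}
Fix a labelled gluing. Its potentials, modulo constants, form a polytope. The vertices of this polytope are integral, because at each of them the tight edges connect the graph. By~(\ref{dual}), $W$ is the support function of the polytope. The optimal potential is unique for generic $c$, so $W$ is linear on each chamber, with the optimal potential as its gradient.

Let $c^0$ lie on the wall $c_S=0$ and on no other. Thus $c^0$ is $\cB$-generic for $\cB=\{S,[V]\setminus S\}$. Each component of the support of an optimal flow has total demand $0$, so the optimal potentials are determined up to a constant on each block. Modulo constants, they therefore form a segment from some $s^-$ to $s^+=s^-+\Lambda\mathbf{1}_S$, where $s^-$ and $s^+$ are integral and $\Lambda\ge0$. When $c$ passes through $c^0$ from $c_S<0$ to $c_S>0$, the gradient of $W$ jumps by $\Lambda\mathbf 1_S$.

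Now $\Lambda$ is the number of optimal potentials that vanish at the first corner of $S$ and take values in $\frac12+\bZ$ outside $S$. Such a potential has no tight edge between the blocks. Hence the sum of $\Lambda$ over all labelled gluings is the number of $c^0$-states whose heights satisfy these two conditions. The conditions depend only on the opening, so by Theorem~\ref{open} this number does not depend on $c^0$. By symmetry of the labels, $\bE\,\Lambda$ is a number $\la_{|S|}$ that depends only on $|S|$, and $\la_{|S|}=\la_{V-|S|}$.

Each wall occurs twice in the stated sum. So the two sides are continuous, are linear on chambers, and have the same jump in gradient across every wall. Their difference is therefore a linear function of $c$. It is invariant under permutations of $[V]$, and the entries of $c$ sum to $0$, so it vanishes.
\end{proof}

It remains to identify the coefficients.

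\begin{proof}[Proof of Theorem~\ref{main}]
Restricting Proposition~\ref{cuts} to demand vectors on $[k]$ gives
\begin{equation}\label{restr}
\bE\,W(c)=\frac14\sum_{\emptyset\ne S\subsetneq[k]}\la^{(k)}_{|S|}\,|c_S|,
\end{equation}
where $\la^{(V)}_j=\la_j$ and
\begin{equation}\label{pascal}
\la^{(k)}_j=\la^{(k+1)}_j+\la^{(k+1)}_{j+1},\qquad 1\le j<k<V.
\end{equation}
It follows that $\la^{(k)}_j=\la^{(k)}_{k-j}$.

Let $\ga^{(k)}_j=(D^{(k)}_j-D^{(k)}_{j-1})/\binom{k-2}{j-1}$. The distances $d(i,1)$, $i\ge2$, are exchangeable, so
\begin{equation}\label{gamma}
\ga^{(k)}_j=\int_0^\infty\Big(\bP\big(d(i,1)\le\rho\text{ for }1<i\le j,\ \ d(i,1)>\rho\text{ for }j<i<k\big)-\mathbf 1_{\{j=k-1,\ \rho>2\db\}}\Big)\,d\rho .
\end{equation}
Splitting this event according to whether $d(k,1)\le\rho$ shows that the $\ga^{(k)}_j$ also satisfy~(\ref{pascal}). A solution of~(\ref{pascal}) is determined by its entries with $j=k-1$. So it suffices to prove that $\la^{(k)}_1=\ga^{(k)}_{k-1}$.

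For $k=2$, taking $c=(-1,1)$ in~(\ref{restr}) gives $\la_1^{(2)}=2\db$, as required. For $k\ge3$, let
\[ c^\ep=(2-k-\ep,\,1,\ldots,1,\,\ep), \]
and take $0<\ep<1$. For $c^\ep$, vertex $1$ supplies all the other vertices. For $c^{-\ep}$, vertex $k$ takes over an amount $\ep$ of the supply to the vertices $2,\ldots,k-1$, and it is best to use it all where it saves the most. Thus
\[ W(c^\ep)-W(c^0)=\ep\,d(1,k),\qquad W(c^{-\ep})-W(c^0)=-\ep\max_{1<x<k}\big(d(1,x)-d(k,x)\big). \]
By~(\ref{restr}), the mean of the sum of the left sides is $\ep\la^{(k)}_1$, since only $S=\{k\}$ and its complement contribute. Theorem~\ref{exchange} with $r=k-2$ now gives
\[ \la^{(k)}_1=\db-\big(D^{(k)}_{k-2}-\db\big)=\ga^{(k)}_{k-1}. \]
This proves~(\ref{formula}). The last assertion follows by summing the equalities $\ga^{(k)}_i=\ga^{(k)}_{k-i}$ over $i\le j$.
\end{proof}

\section{Applications of the transport cost}\label{s7}

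\subsection{Hurwitz numbers and transposition factorizations}

Fix $g$ and a partition $\al$ of $n\ge2$, and let $r=n+l(\al)-2+2g$. Choose uniformly a transitive factorization of a permutation in $\cC_\al$ into $r$ transpositions. Place the factors, in order, at $r$ independent uniform points of a directed circle of length $1$ with a base point. Take $n$ copies of the circle, and at the position of each factor $(a\,b)$ identify the points of copies $a$ and $b$. The resulting directed metric graph is the preimage of a circle through the simple branch points of the corresponding cover.

\begin{corollary}
Theorem~\ref{main} holds for $k$ independent uniform points of this metric graph.
\end{corollary}

\begin{proof}
Let $m\to\infty$ in family (3), and divide distances by $m$. By the Riemann--Hurwitz formula, at most $r$ factors differ from the identity, with equality exactly when they are all transpositions. The number of factorizations with $j$ such factors is a constant times $\binom mj$, so those with $j=r$ dominate. The rescaled distances among $k$ random vertices therefore converge in law to those in the statement. They are bounded by $n$, so both sides of~(\ref{formula}) converge.
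\end{proof}

\subsection{The assignment problem in genus $0$}

Take a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces, multiply its distances by $(9/8n)^{1/4}$, and give it the uniform probability measure on vertices. As $n\to\infty$, it converges in law for the Gromov--Hausdorff--Prokhorov topology to the \emph{Brownian surface} of genus $g$, with metric $d$ and probability measure $\mu$ (see~\cite{lg2,m2} for $g=0$, and~\cite[Theorem 1.1]{bm}). In particular, the distances among $k$ random vertices converge in law to the distances among $k$ independent points of law $\mu$.

For $g=0$ the limit is the \emph{Brownian sphere}. In this case the rescaled radius has bounded moments~\cite{cs}, so Theorem~\ref{main} passes to the limit. In this subsection, $\db$ denotes the mean distance between two independent points of the Brownian sphere.

\begin{theorem}\label{sphere}
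For a demand vector $c$ on $k\ge2$ independent points of law $\mu$ in the Brownian sphere,
\begin{equation}\label{sphereW}
\bE\,W(c)=\frac{\db}{2}\sum_{\emptyset\ne S\subsetneq[k]}\frac{(\frac14)_{|S|-1}\,(\frac14)_{k-|S|-1}}{(\frac12)_{k-2}}\,|c_S| .
\end{equation}
In particular, the assignment cost between two independent samples of $N$ points satisfies
\[ \bE\,W_N=\db\,\sum_{l=0}^{N-1}(-1)^l\binom{N}{l+1}\frac{(\frac14)_l\,(\frac12)_l}{(\frac34)_l\;l!},\qquad\text{and}\qquad \bE\,W_N\sim\frac{4\,\Gamma(1/4)}{3\pi}\,\db\,N^{3/4}\quad\text{as }N\to\infty. \]
\end{theorem}

Thus $\bE\,W_2=\frac{11}6\db$ and $\bE\,W_3=\frac{145}{56}\db$.

To prove the theorem we must evaluate~(\ref{gamma}). Let $B_\rho$ be the ball of radius $\rho$ about a point of law $\mu$, and define a measure $\nu$ on $(0,1)$ by
\[ \int\phi\,d\nu=\bE\int_0^\infty\phi\big(\mu(B_\rho)\big)\,\mathbf 1_{\{0<\mu(B_\rho)<1\}}\,d\rho . \]

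\begin{lemma}\label{beta}
The measure $\nu$ is $2\db$ times the Beta$(\frac14,\frac14)$ distribution.
\end{lemma}

\begin{proof}
We use two standard facts about the Brownian snake. First, the image of $\mu$ under the distance from a point of law $\mu$ is, up to translation, the occupation measure of the tip of a snake excursion of duration $1$~\cite{cs,lg2}.

Second, let $\bN_x$ be the excursion measure of the snake started at $x$. Under $\bN_x$ the duration $t$ has density proportional to $t^{-3/2}$, and displacements scale as $t^{1/4}$. Let $\si_+$ and $\si_-$ be the times that the tip spends above and below $0$. For $a,b>0$, the function $u(x)=\bN_x[1-e^{-a\si_+-b\si_-}]$ is monotone and continuously differentiable. It satisfies $u''=4u^2-2a$ for $x>0$ and $u''=4u^2-2b$ for $x<0$, with limits $A=\sqrt{a/2}$ at $+\infty$ and $B=\sqrt{b/2}$ at $-\infty$ (see~\cite{lg1}, and~\cite{lgr} for the use of this equation to study $\si_\pm$).

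Integrating once, we obtain
\[ u'=-\sqrt{8/3}\,(u-A)\sqrt{u+2A}\quad(x>0),\qquad u'=\sqrt{8/3}\,(u-B)\sqrt{u+2B}\quad(x<0). \]
Equating the two expressions at $0$ gives $u(0)=\frac23(A^2+AB+B^2)/(A+B)$. Hence $u(0)+2A=\frac23(2A+B)^2/(A+B)$, and
\[ \int_0^\infty(u-A)\,dx=\sqrt{3/2}\,\Big(\sqrt{u(0)+2A}-\sqrt{3A}\Big)=\frac{2A+B}{\sqrt{A+B}}-3\sqrt{A/2}. \]
Adding the corresponding expression for $x<0$ gives
\[ \int_0^\infty(u-A)\,dx+\int_{-\infty}^0(u-B)\,dx=3\Big(\sqrt{A+B}-\sqrt{A/2}-\sqrt{B/2}\Big). \]
Now apply $-\partial_a\partial_b$. This may be done under the integral sign by Tonelli's theorem, since $-\partial_a\partial_bu\ge0$. The left side becomes $\int_\bR\bN_x[\si_+\si_-e^{-a\si_+-b\si_-}]\,dx$. By scaling and the first fact, this is a constant multiple of
\[ \int_0^\infty t^{3/4}\int\theta(1-\theta)\,e^{-t(a(1-\theta)+b\theta)}\,\nu(d\theta)\,dt . \]
The right side becomes a constant multiple of $(ab)^{-1/2}(\sqrt a+\sqrt b)^{-3/2}$. With $a=1$ and $b=1-z$, we obtain, for some constant $C$,
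\[ \int\frac{\theta(1-\theta)\,\nu(d\theta)}{(1-z\theta)^{7/4}}=\frac{C}{\sqrt{1-z}}\left(\frac{2}{1+\sqrt{1-z}}\right)^{3/2}=C\sum_{j\ge0}\frac{(\frac54)_j(\frac74)_j}{(\frac52)_j}\frac{z^j}{j!}. \]
The last step is the classical evaluation of ${}_2F_1(p,p+\frac12;2p;z)$ at $p=\frac54$. So the measure $\theta(1-\theta)\nu(d\theta)$ has moments $C(\frac54)_j/(\frac52)_j$, and is a multiple of Beta$(\frac54,\frac54)$. Therefore $\nu$ is a multiple of Beta$(\frac14,\frac14)$. Its mass is $2\db$, because $\db=\int(1-\theta)\,\nu(d\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sphere}]
For independent points,~(\ref{gamma}) gives $\ga^{(k)}_j=\int\theta^{j-1}(1-\theta)^{k-j-1}\nu(d\theta)$ when $j\le k-2$. This also holds for $j=k-1$, because $\ga^{(k)}_{k-1}=\ga^{(k)}_1$ and $\nu$ is symmetric with mass $2\db$. Lemma~\ref{beta} now gives~(\ref{sphereW}).

For the assignment cost, let $Y_i$ be a random walk started at $0$, with steps $1$ and $-1$ each of probability $q=\theta(1-\theta)$, and step $0$ otherwise. If each of the $2N$ points belongs to $S$ independently with probability $\theta$, then $c_S$ has the law of $Y_N$. Also $\bE|Y_N|=2q\sum_{i<N}\bP(Y_i=0)$, and the characteristic function of a step is $1-4q\sin^2(t/2)$. Thus
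\[ \bE\,W_N=\int\frac{\bE|Y_N|}{4q}\,\nu(d\theta)=\db\,\sum_{i=0}^{N-1}\bE\,(1-\xi\eta)^i, \]
where $\xi=4q$ has law Beta$(\frac14,\frac12)$, and $\eta=\sin^2(t/2)$ is independent of $\xi$ with law Beta$(\frac12,\frac12)$. The exact formula follows from
\[ \bE\,\xi^l=\frac{(\frac14)_l}{(\frac34)_l},\qquad \bE\,\eta^l=\frac{(\frac12)_l}{l!},\qquad\sum_{i<N}\binom il=\binom N{l+1}. \]
Finally, write $\beta$ for the beta integral $\mathrm B(\frac14,\frac12)$. As $\ep\to0$ we have $\bP(\xi<\ep)\sim4\ep^{1/4}/\beta$, while $\bE\,\eta^{-1/4}=\beta/\pi$. By dominated convergence, $\bP(\xi\eta<\ep)\sim\frac4\pi\ep^{1/4}$. Hence $\bE(1-\xi\eta)^i\sim\frac4\pi\Gamma(\frac54)\,i^{-1/4}$, and summing over $i<N$ gives the asymptotic formula.
\end{proof}

\subsection{Voronoi cells in arbitrary genus}

Theorem~\ref{exchange} is an identity in law, so it passes to the Brownian surface of any genus with no need for moment bounds.

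\begin{theorem}\label{voronoi}
Let $v_1,\ldots,v_k$ be independent points of law $\mu$ in the Brownian surface of genus $g$, where $k\ge2$, and let $t_2,\ldots,t_k\in\bR$. Then the volume of the cell
\[ \{x: d(v_1,x)\le d(v_i,x)+t_i\text{ for }i=2,\ldots,k\} \]
has the same law as the volume of the closed ball with center $v_1$ and radius $\min_{i\ge2}\big(d(v_1,v_i)+t_i\big)$.
\end{theorem}

\begin{proof}
Let $x_1,\ldots,x_r$ be further independent points of law $\mu$. The $r$th moments of the two volumes are
\[ \bP\Big(\max_j\big(d(v_1,x_j)-d(v_i,x_j)\big)\le t_i\text{ for }i\ge2\Big),\qquad \bP\Big(\max_jd(x_j,v_1)-d(v_i,v_1)\le t_i\text{ for }i\ge2\Big). \]
These are equal by Theorem~\ref{exchange}, and the moments determine a law on $[0,1]$.
\end{proof}

Distances from $v_1$ to independent points are almost surely distinct~\cite{ch}. So when all $t_i=0$, the volume of the ball is the minimum of $k-1$ independent uniform variables, whatever the genus. This explains the second moment found by Chapuy. It also agrees with his conjecture that the vector of cell volumes is uniform on the simplex; for work on that conjecture and its analogue for trees, see~\cite{aacfg,gui,sun}.

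\end{document}
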